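# Optimal Spectral Gaps for Random Regular Subgraphs of Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a $D$-regular graph on $n$ vertices with a mild spectral gap, and let $H$ be a uniformly random $d$-regular spanning subgraph of $G$, with $d\ge3$ fixed. We prove that $\|A_H-(d/D)A_G\|\to2\sqrt{d-1}$ in probability when $D\gg n^{1/r_d}$, where $r_d\ge2$ depends only on $d$, and that this threshold cannot be lowered. We also locate all outlying eigenvalues of $H$. In particular, in this range Alon's second eigenvalue conjecture holds inside $G$ exactly when the nontrivial eigenvalues of $G$ are at most $(1+o(1))D/\sqrt{d-1}$ in modulus. Finally, we show that every expander of this quality, of degree at least a suitable power of $\log n$, contains an almost Ramanujan $d$-regular spanning subgraph.

## 1 Introduction

In this paper, we determine the extreme eigenvalues of a random regular graph whose edges must be taken from a prescribed host graph. Specifically, fix $d\ge3$, put $q=d-1$, and let $G$ be a $D$-regular graph on a set $V$ of $n$ vertices, with $dn$ even. A *$d$-factor* of $G$ is a $d$-regular spanning subgraph. Write $A_F$ for the adjacency matrix of a regular graph $F$, write $\lambda_1(F)\ge\dots\ge\lambda_n(F)$ for its eigenvalues, and set $\lambda(F)=\max(\lambda_2(F),-\lambda_n(F))$. Every $d$-regular graph $H$ has $\lambda(H)\ge2\sqrt q-o(1)$ (Nilli, 1991), and $H$ is called *almost Ramanujan* if $\lambda(H)\le2\sqrt q+o(1)$. We ask for which hosts a random $d$-factor is almost Ramanujan.

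For the complete graph, this question is the conjecture of Alon (1986), proved by Friedman (2008). Other proofs were given by Bordenave (2020) and Chen et al. (2024), and Huang et al. (2024) identified the fluctuations. Sharp results are also available for models built from a fixed number of blocks of exchangeable vertices. These include random lifts (Bordenave and Collins, 2019) and, closest to our work, the degree regular block model. For a permutation version of the latter, Bowen (2026) proves strong convergence and locates the outliers; he also announces joint work with Embry on the configuration version. For graphs with independent edges and low-rank expectation, the non-backtracking matrix is treated by Bordenave et al. (2018) and Stephan and Massoulié (2022).

Much less is known for a general host. The solution of the Kadison–Singer problem (Marcus et al., 2015) shows that an expander contains a bounded-degree expander, but it gives neither regularity nor the optimal constant. The sparsifiers of Batson et al. (2012) are weighted, and use twice as many edges as a Ramanujan graph of the same quality. Becchetti et al. (2020) find, inside a sufficiently good dense expander, a bounded-degree subgraph with constant conductance. To our knowledge, even the existence of an almost Ramanujan $d$-factor in every good dense expander was open. The difficulty is that a general host has no symmetry, and there are no exact formulas for subgraph probabilities, on which the trace and polynomial methods depend.

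Let $P=A_G/D$ have eigenvalues $\theta_1\ge\dots\ge\theta_n$, and let $H$ be a uniformly random $d$-factor. Our first main result, Theorem 3.2, is that
$$\|A_H-dP\|\to2\sqrt q\quad\text{in probability}\tag{1.1}$$
whenever $\lambda(G)\le D-D^{9/10}$ and $D^{r_d}/n\to\infty$. Here $r_d$ is the smallest cyclomatic number of a finite graph whose presence forces an outlier. We have $r_3=2$, $r_d\ge2$ and $r_d\to\infty$, so $D\gg\sqrt n$ always suffices. Our second main result, Theorem 3.3, is that, uniformly in $i$,
$$\max(\lambda_i(H),2\sqrt q)=\varphi(\theta_i)+o(1),\qquad \varphi(\theta)=\begin{cases}2\sqrt q,&\theta\le q^{-1/2},\\ q\theta+1/\theta,&\theta>q^{-1/2},\end{cases}\tag{1.2}$$
and likewise at the lower edge. The function $\varphi$ and the Kesten–Stigum threshold $q^{-1/2}$ are those of the block model in Bowen (2026). In (1.2), the host need have no block structure, may be sparse, and may produce unboundedly many outliers.

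In Section 4 we deduce that $H$ is almost Ramanujan exactly when $\lambda(G)/D\le q^{-1/2}+o(1)$, and we show that (1.1) can fail when $D^{r_d}=O(n)$. Conditioning on the girth removes this obstruction, and gives almost Ramanujan factors in hosts of polylogarithmic degree. We do not treat hosts of bounded degree, and we obtain no rate of convergence.

Our approach separates two possible sources of an outlier. On a set that is sparse in $G$, each independent cycle of $H$ has a large probability cost, so it is enough to count how many cycles an outlier needs. On a set that is dense in $G$, we show that an unexpected eigenvector makes a Gaussian partition function exponentially larger than its mean. Splitting a quadratic form into two such parts goes back to Friedman et al. (1989). Detecting an outlier through a partition function is the method of Guionnet and Husson (2020) for Wigner matrices, and related Gaussian entropy arguments appear in Backhausz and Szegedy (2019) and Austin (2025). We need edge probabilities only up to a factor $1+o(1)$, and we do not use Friedman's theorem.

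The rest of the paper proceeds as follows. Section 2 develops deterministic tools, Section 3 contains the main results, and Section 4 draws their consequences. The remaining proofs are in Section 5, and two families of hosts are worked out in Section 6. Appendix A states the standard inequalities that we use.

## 2 The Bethe Hessian and Flat Vectors

This section collects the deterministic facts behind our results. Their proofs are given in Section 5.1. Graphs are simple unless stated otherwise, $e(F)$ is the number of edges of $F$, and $X\succeq Y$ means that $X-Y$ is positive semidefinite. Constants $c,C$ may depend on $d$ and change from line to line. Put $t_*=q^{-1/2}$.

For a graph $F$ of maximum degree at most $d$ and $|t|<t_*$, the *Bethe Hessian* $M_F(t)$ (Saade et al., 2014; Fan and Montanari, 2017) is the symmetric matrix defined by
$$\langle y,M_F(t)y\rangle=\|y\|^2+\sum_{uv\in E(F)}b_t(y_u,y_v),\qquad b_t(x,x')=\frac{t^2x^2+t^2x'^2-2txx'}{1-t^2}.$$
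We will repeatedly use that
$$x'^2+b_t(x,x')=\frac{(x'-tx)^2}{1-t^2},\qquad b_t(x,0)\ge0,\qquad |b_t|\le5\ \text{ on }[-1,1]^2.\tag{2.1}$$
If $F$ is $d$-regular, then
$$M_F(t)=\frac{1-tA_F+qt^2}{1-t^2}.\tag{2.2}$$
The following is a version of a notion of Friedman (2008).

**Definition 1.** A *tangle* is a finite connected graph $F$ of maximum degree at most $d$ such that $M_F(t)\not\succeq0$ for some $|t|<t_*$. We let $r_d$ be the smallest cyclomatic number $e(F)-|V(F)|+1$ of a tangle.

Since $b_t(x,x')\ge b_{|t|}(|x|,|x'|)$, one may take $t>0$ and a nonnegative test vector in this definition.

**Lemma 2.1.** *We have $2\le r_d<\infty$, $r_d>(1+\sqrt q)/2$ and $r_3=2$. The value $r_d$ is attained by a tangle of minimum degree at least $2$.*

The next lemma contains the Alon–Boppana bound, and shows that tangles create outliers.

**Lemma 2.2.** *Let $H$ be $d$-regular.*

*(a) For each $\varepsilon>0$ there is a unit vector $y$ with $|\operatorname{supp}y|\le C(\varepsilon)$ and $\langle y,A_Hy\rangle\ge2\sqrt q-\varepsilon$.*

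*(b) If $H$ contains a tangle $F$, there is a unit vector $y$ with $|\operatorname{supp}y|\le C(F)$ and $\langle y,A_Hy\rangle\ge2\sqrt q+c(F)$, where $c(F)>0$.*

On a tree, $M_F(t)$ is the inverse covariance of the Gaussian Markov field with edge correlation $t$. A graph of large girth carries a Gaussian field with nearly the same edge marginals and entropy, even when $M_F(t)$ is indefinite.

**Lemma 2.3.** *Fix $|t|<t_*$. There are $C_t$ and $\varepsilon_\ell\to0$ such that, for every finite graph $F$ of maximum degree at most $d$ and girth greater than $\ell$, some positive definite matrix $\Gamma$ with $\|\Gamma\|\le C_t$ satisfies*
$$|\Gamma_{vv}-1|\le\varepsilon_\ell,\qquad|\Gamma_{uv}-t|\le\varepsilon_\ell\ \ (uv\in E(F)),\qquad|\log\det\Gamma-e(F)\log(1-t^2)|\le\varepsilon_\ell|V(F)|.$$

Next, a lower bound on a matrix only has to be tested on bounded vectors, with an error proportional to the size of the support. A reduction of this kind is used by Bilu and Linial (2006).

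**Lemma 2.4.** *For all $\varepsilon,B>0$ there is $\eta>0$ with the following property. If $X$ is symmetric with absolute row sums at most $B$, and $\langle y,Xy\rangle\ge-\eta|\operatorname{supp}y|$ for all $y\in[-1,1]^V$, then $X\succeq-\varepsilon$.*

The images of such vectors under $P$ have small nets, by Maurey's sampling argument (Pisier, 1981).

**Lemma 2.5.** *For $\kappa>0$ and $1\le s\le n$ there is a set $\mathcal N_s(\kappa)\subset[-1,1]^V$ of at most $(2n)^{\lceil s/(\kappa D)\rceil}$ vectors, each of $\ell^1$ norm at most $s$, such that every $y\in[-1,1]^V$ with $|\operatorname{supp}y|=s$ satisfies $\|Py-f\|^2\le\kappa s$ for some $f\in\mathcal N_s(\kappa)$.*

Finally, we describe the operator that will model the action of $A_H$ on an eigenvector of $P$. Define polynomials $p_k$ by
$$\sum_{k\ge0}p_k(x)t^k=\frac{1-t^2}{1-tx+qt^2}.$$
The entries of $p_k(A_H)$ count the non-backtracking walks of length $k$ in a $d$-regular graph $H$. For $\theta\in[-1,1]$, let $J_\theta$ be the symmetric tridiagonal operator on $\ell^2(\mathbb Z_+)$ with diagonal $(d\theta,-\theta,0,0,\dots)$ and off-diagonal $(\sqrt{d(1-\theta^2)},\sqrt q,\sqrt q,\dots)$. Let $E_0$ be the projection onto the first basis vector $e_0$.

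**Lemma 2.6.** *(a) $\langle e_0,p_k(J_\theta)e_0\rangle=dq^{k-1}\theta^k$ for $k\ge1$.*

*(b) $J_\theta-d\theta E_0\preceq2\sqrt q$.*

*(c) $J_\theta\preceq\varphi(\theta)$. If $\theta>t_*$, the spectral measure of $J_\theta$ at $e_0$ has an atom at $\varphi(\theta)$.*

## 3 Eigenvalues of Random Factors

This section presents our main results: Section 3.1 treats the centered adjacency matrix, and Section 3.2 the outliers. We consider a sequence of hosts with $n\to\infty$, and integers $g=g_n$, such that
$$\frac{\lambda(G)}D\le1-D^{-1/10},\qquad\frac{\log D}{\log\log n}\to\infty,\qquad3\le g\le\tfrac12\log_dD.\tag{3.1}$$
Let $H$ be uniform among the $d$-factors of $G$ of girth at least $g$, and write $A=A_H$. Such factors exist for large $n$, by Lemma 5.1 below. The choice $g=3$ gives the uniformly random $d$-factor. In this section we also assume that
$$D^{r_d}/n\to\infty\qquad\text{or}\qquad g/\log\log n\to\infty.\tag{3.2}$$
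We write "w.h.p." for "with probability tending to one".

### 3.1 The Centered Adjacency Matrix

All the probabilistic work goes into the following theorem.

**Theorem 3.1.** *Assume (3.1) and (3.2).*

*(i) For each fixed $|t|<t_*$ and $\varepsilon>0$, w.h.p. $M_H(t)+d\,tP\succeq-\varepsilon$.*

*(ii) For each fixed $k\ge1$, $\|P(p_k(A)-dq^{k-1}P^k)P\|\to0$ in probability.*

*Proof sketch.* For (i), we use Lemma 2.4 and split the support of a test vector according to its density in $G$. The dense part lies in one of a small family of sets, on which Proposition 5.1 bounds the quadratic form. The sparse part is controlled by Proposition 5.2. For (ii), we compare non-backtracking walks in $H$ with random walks in $G$. Section 5.2 gives the complete proof. ∎

We can now prove the first main result.

**Theorem 3.2.** *Under (3.1) and (3.2), $\|A_H-dP\|\to2\sqrt{d-1}$ in probability.*

*Proof.* A unit vector with bounded support has $|\langle y,Py\rangle|=O(1/D)$, so Lemma 2.2(a) gives the lower bound.

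For the upper bound, a diagonal argument gives events of probability tending to one on which Theorem 3.1 holds, for every rational $t$ and every $k$, with deterministic errors tending to zero. It therefore suffices to treat a deterministic sequence of such graphs, along an arbitrary free ultrafilter. Let $\mathbf A,\mathbf P$ be the operators induced by $A,P$ on the ultraproduct of the Hilbert spaces $\ell^2(V)$. Recall that norms and spectral edges in the ultraproduct are the limits of those of the matrices, and that continuous functional calculus acts termwise.

Let $\mathcal S$ be the closure of the range of $\mathbf P$. For continuous $\chi$, put $m_\chi(\theta)=\langle e_0,\chi(J_\theta)e_0\rangle$, which is continuous in $\theta$. Theorem 3.1(ii), Lemma 2.6(a) and polynomial approximation give
$$\langle f,\chi(\mathbf A)f'\rangle=\langle f,m_\chi(\mathbf P)f'\rangle,\qquad f,f'\in\mathcal S.\tag{3.3}$$
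Let $\mathcal K$ be the smallest closed $\mathbf A$-invariant subspace containing $\mathcal S$. It reduces both operators, and $\mathbf P=0$ on $\mathcal K^\perp$. Letting $t\uparrow t_*$ in Theorem 3.1(i) and using (2.2), we get $\mathbf A\preceq2\sqrt q$ on $\mathcal K^\perp$.

To handle $\mathcal K$, let $\mathbf J$ be the operator on $\ell^2(\mathbb Z_+)\otimes\mathcal S$ obtained by substituting $\mathbf P$ for $\theta$ in $J_\theta$. By (3.3), the map $p(\mathbf A)f\mapsto p(\mathbf J)(e_0\otimes f)$, for polynomials $p$, extends to a linear isometry on $\mathcal K$ intertwining $\mathbf A$ with $\mathbf J$. The projection of $p(\mathbf A)f$ onto $\mathcal S$ and the zeroth coordinate of its image both equal $m_p(\mathbf P)f$. So the isometry also intertwines $h(\mathbf P)$ with $E_0\otimes h(\mathbf P)$, for every continuous $h$ with $h(0)=0$. The spectral theorem for $\mathbf P$ now yields
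$$\mathbf A-h(\mathbf P)\preceq\max\Big\{2\sqrt q,\ \sup_{|\theta|\le1}\sup\operatorname{spec}\big(J_\theta-h(\theta)E_0\big)\Big\}.\tag{3.4}$$
With $h(\theta)=d\theta$, Lemma 2.6(b) gives $\mathbf A-d\mathbf P\preceq2\sqrt q$. By (2.2) and the parity of $p_k$, the conclusions of Theorem 3.1 are invariant under $(A,P,t)\mapsto(-A,-P,-t)$. Hence also $\mathbf A-d\mathbf P\succeq-2\sqrt q$. ∎

### 3.2 Outliers

The same representation identifies every eigenvalue outside the bulk.

**Theorem 3.3.** *Under (3.1) and (3.2), both*
$$\max_i\big|\max(\lambda_i(H),2\sqrt q)-\varphi(\theta_i)\big|\qquad\text{and}\qquad\max_i\big|\max(-\lambda_i(H),2\sqrt q)-\varphi(-\theta_i)\big|$$
*tend to zero in probability.*

*Proof.* We keep the setting of the previous proof. By the symmetry used there, it suffices to treat the first quantity. Take any sequence $i=i_n$, and let $\theta$ and $\lambda$ be the limits of $\theta_i$ and $\lambda_i(H)$ along the ultrafilter.

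We first show that $\lambda\le\varphi(\theta)$. This is trivial if $\theta=1$, since $\varphi(1)=d$. Otherwise take $\max(\theta,0)<\theta'<\theta''<1$, and a continuous $h\ge0$ equal to $0$ on $[-1,\theta']$ and to $d$ on $[\theta'',1]$. By Lemma 2.6(b) and (c), the right side of (3.4) is at most $\varphi(\theta'')$. Along the ultrafilter, $h(P)$ has rank less than $i$. Thus $\lambda\le\varphi(\theta'')$, and we let $\theta''\downarrow\max(\theta,0)$.

It remains to show that $\lambda\ge\varphi(\theta)$ when $\theta>t_*$. Take $t_*<\theta'<\theta''<\theta$ and $\chi(x)=(x-\varphi(\theta'))_+$. By Lemma 2.6(c), $m_\chi$ has a positive minimum on $[\theta'',1]$. By (3.3), $\chi(A)$ is then positive definite, along the ultrafilter, on the span of the top $i$ eigenvectors of $P$. So $\chi(A)$ has rank at least $i$, which gives $\lambda\ge\varphi(\theta')$. Let $\theta'\uparrow\theta$. ∎

## 4 Implications

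Section 4.1 characterizes the hosts in which Alon's conjecture holds. Section 4.2 gives an existence theorem for sparser hosts, and Section 4.3 shows that the degree threshold in (3.2) is sharp.

### 4.1 Alon's Conjecture Inside a Host

Theorem 3.3 with $i=2$ and $i=n$, together with the Alon–Boppana bound, gives the following.

**Corollary 4.1.** *Suppose that $\lambda(G)\le D-D^{9/10}$ and $D^{r_d}/n\to\infty$. A uniformly random $d$-factor $H$ of $G$ satisfies*
$$\lambda(H)-\varphi(\lambda(G)/D)\to0\quad\text{in probability}.$$
*In particular, $\lambda(H)\to2\sqrt{d-1}$ in probability if and only if $\limsup\lambda(G)/D\le1/\sqrt{d-1}$.*

### 4.2 Almost Ramanujan Subgraphs

**Corollary 4.2.** *For all $d\ge3$ and $\varepsilon>0$ there is $C$ with the following property. Let $G$ be $D$-regular on $n\ge C$ vertices, with $dn$ even, $D\ge(\log n)^C$ and $\lambda(G)\le D/\sqrt{d-1}$. Then $G$ has a $d$-factor $H$ with $\lambda(H)\le2\sqrt{d-1}+\varepsilon$.*

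*Proof.* A sequence of counterexamples with $C\to\infty$ would satisfy (3.1) and (3.2) with $g=\lfloor\frac12\log_dD\rfloor$. This contradicts Theorem 3.3. ∎

### 4.3 Failure Below the Degree Threshold

**Theorem 4.1.** *Assume (3.1) with $g=3$, and suppose that $D^{r_d}=O(n)$. Suppose also that $V$ can be partitioned into cliques of $G$, each of size at least a fixed positive multiple of $D$. Then there is $c>0$ such that, for large $n$, with probability at least $c$ both $\lambda_2(H)$ and $\|A_H-dP\|$ exceed $2\sqrt q+c$.*

*Proof.* Let $F$ be a tangle of cyclomatic number $r=r_d$ and minimum degree at least $2$. Let $X$ count the copies of $F$ in $H$ that lie inside one of the cliques. Iterating Lemma 5.1(c) below shows that a given subgraph $F'\subset G$ of bounded size lies in $H$ with probability
$$(1+o(1))(dD)^{-e(F')}\prod_{v\in V(F')}d(d-1)\cdots(d-\deg_{F'}v+1).$$
Hence $\mathbb EX$ is of order $n/D^r$, which is bounded below. Vertex-disjoint pairs of copies contribute at most $(1+o(1))(\mathbb EX)^2$ to $\mathbb EX^2$.

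If two distinct copies meet, the second adds more edges than vertices to the first, since it is connected with minimum degree at least $2$. Such pairs contribute $O(n/D^{r+1})=o(\mathbb EX)$. Therefore $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2$ is bounded below. When $X>0$, the vector of Lemma 2.2(b) gives both conclusions, because $\langle y,Py\rangle$ and $\langle y,\mathbf 1\rangle^2/n$ are $o(1)$. ∎

Such hosts can be very good expanders. Fix a large $k$ and take $k$-regular graphs $G_0$ on $n_0\to\infty$ vertices with $\lambda(G_0)/k$ small. Replace each vertex by a clique of size $m\sim n_0^{1/(r_d-1)}$, and each edge by a complete bipartite graph. The resulting host has $D^{r_d}\asymp n$ and $\lambda(G)/D\le(\lambda(G_0)+1)/(k+1)+o(1)$, which is less than $t_*$.

## 5 Proofs

Section 5.1 proves the lemmas of Section 2, and Section 5.2 proves Theorem 3.1.

### 5.1 Proofs of Section 2

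*Proof of Lemma 2.1.* If a connected graph has cyclomatic number at most $1$, its edges can be assigned injectively to endpoints, so $M_F(t)\succeq0$ by (2.1). By the same identity, deleting a leaf from a tangle leaves a tangle. Next,
$$(1-t^2)\langle y,M_F(t)y\rangle=t\sum_{uv\in E(F)}(y_u-y_v)^2+(1-t)\sum_v\big(1-(\deg v-1)t\big)y_v^2.$$
Taking $y$ constant shows that $K_{d+1}$ is a tangle, with $1/q<t<t_*$. For $d=3$, so is $K_4$ minus an edge, with $2/3<t<t_*$. Finally, a connected graph of minimum degree at least $2$ and cyclomatic number $r$ has all degrees at most $2r$. By the display, it can be a tangle only if $(2r-1)t_*>1$. ∎

*Proof of Lemma 2.2.* Suppose that $T$ covers a component of $H$, and that $z$ is a finitely supported vector on $T$. Let $y_v$ be the $\ell^2$ norm of $z$ on the fibre over $v$. The edges above an edge of $H$ form a matching between two fibres. So $\|y\|=\|z\|$ and, by Cauchy–Schwarz, $\langle y,A_Hy\rangle\ge\langle z,A_Tz\rangle$. For (a), take $T$ to be the $d$-regular tree, whose spectrum is $[-2\sqrt q,2\sqrt q]$.

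For (b), let $T$ be the $d$-regular graph obtained by attaching trees to $F$. The inclusion $F\subset H$ extends to a covering map from $T$. Choose $0<t<t_*$ and $z$ with $\langle z,M_F(t)z\rangle<0$. Extend $z$ along the trees by multiplying by $t$ at each step; this vector is in $\ell^2$ because $qt^2<1$. By (2.1), $\langle z,M_T(t)z\rangle<0$. By (2.2), $\langle z,A_Tz\rangle>(qt+1/t)\|z\|^2$, and $qt+1/t>2\sqrt q$. Now truncate $z$. ∎

*Proof of Lemma 2.3.* Let $|\tau|\le|t|$. On any tree $T$, direct multiplication shows that $M_T(\tau)$ times the kernel $\tau^{\operatorname{dist}(u,v)}$ is the identity. On the $d$-regular tree, (2.2) places the spectrum of $M_T(\tau)$ in an interval $[a,b]\subset(0,\infty)$ depending only on $d$ and $t$. The columns of the kernel are square summable, so the kernel is the bounded inverse of $M_T(\tau)$. The kernel of a subtree is a compression of this inverse. Hence $M_T(\tau)$ has spectrum in $[a,b]$ for every tree of maximum degree at most $d$.

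Let $u,v$ be equal or adjacent in $F$. Let $\tilde u,\tilde v$ be equal or adjacent lifts to the universal cover $T$ of their component. For a fixed continuous $\psi$,
$$\psi(M_F(\tau))_{uv}=\psi(M_T(\tau))_{\tilde u\tilde v}+o(1)\qquad\text{as }\ell\to\infty,\tag{5.1}$$
uniformly in $F,u,v,\tau$. Indeed, equality holds for a polynomial once $\ell$ is large, and the operators are uniformly bounded.

Choose a smooth bounded $h>0$ with $h(x)=1/x$ near $[a,b]$, and set $\Gamma_\tau=h(M_F(\tau))$ and $\Gamma=\Gamma_t$. The claims about the entries follow from (5.1). The derivative $M_F'(\tau)$ is supported on the diagonal and the edges. Applying (5.1) to $h'/h$, which equals $-1/x$ on $[a,b]$, gives
$$\begin{aligned}\frac{d}{d\tau}\log\det\Gamma_\tau&=\operatorname{Tr}\big[(h'/h)(M_F(\tau))\,M_F'(\tau)\big]\\&=-e(F)\Big[2\Big(\frac{\tau^2}{1-\tau^2}\Big)'-2\tau\Big(\frac{\tau}{1-\tau^2}\Big)'\Big]+o(|V(F)|).\end{aligned}$$
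The last bracket equals $2\tau/(1-\tau^2)$. Since $\Gamma_0=I$, integration completes the proof. ∎

*Proof of Lemma 2.4.* Suppose that $\|z\|=1$ and $\langle z,Xz\rangle<-\varepsilon$. Put $L=4B/\varepsilon$, and let $\omega$ be uniform on $[0,1]$. Split $z=\sum_jz^j$ according to the value $j$ of $\lfloor\omega+L^{-1}\log|z_v|\rfloor$. Coordinates $u,v$ are separated with probability at most $L^{-1}\big|\log|z_u/z_v|\big|$. Since $xx'|\log(x/x')|\le x^2+x'^2$ for $x,x'>0$,
$$\mathbb E\Big|\langle z,Xz\rangle-\sum_j\langle z^j,Xz^j\rangle\Big|\le\frac{2B}L=\frac\varepsilon2.$$
So some piece satisfies $\langle z^j,Xz^j\rangle<-\frac\varepsilon2\|z^j\|^2$. After rescaling, its nonzero entries have modulus in $[e^{-L},1]$. Thus $\eta=\frac\varepsilon2e^{-2L}$ works. ∎

*Proof of Lemma 2.5.* Put $m=\lceil s/(\kappa D)\rceil$. For $v_1,\dots,v_m\in V$ and signs $\sigma_i$, let $z=\frac sm\sum_i\sigma_i\mathbf 1_{v_i}$. Let $\mathcal N_s(\kappa)$ consist of all the vectors $Pz$, truncated entrywise to $[-1,1]$.

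Given $y$, sample the pairs $(v_i,\sigma_i)$ independently, with $v_i$ uniform on $\operatorname{supp}y$ and $\mathbb E[\sigma_i\mid v_i]=y_{v_i}$. The columns of $P$ have squared norm $1/D$, so $\mathbb E\|Pz-Py\|^2\le s^2/(mD)\le\kappa s$. Truncation does not increase the distance to $Py\in[-1,1]^V$. ∎

*Proof of Lemma 2.6.* Write $\lambda>2\sqrt q$ as $qt+1/t$ with $0<t<t_*$. The block of $\lambda-J_\theta$ with indices at least $2$ is positive, and its inverse has corner entry $t$. The Schur complement at index $1$ is therefore $\lambda+\theta-qt=1/t+\theta>0$. The Schur complement at index $0$ is
$$\sigma=\lambda-d\theta-\frac{d(1-\theta^2)}{1/t+\theta}=\frac{(1-t^2)(1-q\theta t)}{t(1+\theta t)}.$$
Thus $\lambda-J_\theta$ is positive when $q\theta t<1$, that is, when $\lambda>\varphi(\theta)$. Moreover, $1/\sigma$ is the Stieltjes transform of the spectral measure at $e_0$, and it has a pole at $\varphi(\theta)$ if $\theta>t_*$. This proves (c).

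For small $t$,
$$\sum_kt^k\langle e_0,p_k(J_\theta)e_0\rangle=\frac{1-t^2}{t\sigma}=\frac{1+\theta t}{1-q\theta t},$$
which gives (a). For (b) we need $\sigma+d\theta>0$. This follows from
$$\lambda(1/t+\theta)-d(1-\theta^2)>(q+1)\theta^2+2\sqrt q\,\theta+q-1>0,$$
where the last inequality holds because $q<q^2-1$ for $q\ge2$. ∎

### 5.2 Proofs of Section 3

We assume (3.1) throughout, and take $n$ large. Condition (3.2) enters only through Proposition 5.2(a). The proof of Theorem 3.1 has two layers.

1. Propositions 5.1 and 5.2 control the parts of a test vector that are dense and sparse in $G$. Together they give part (i).
2. Lemmas 5.1 and 5.2 describe the law of $H$. They yield both propositions, as well as part (ii).

For $S\subset V$, let $\omega_S=P\mathbf 1_S$, so that $\omega_S(v)$ is the fraction of the $G$-neighbors of $v$ lying in $S$. For disjoint sets $W$ and $S_0$, call $W$ *attached* to $S_0$ if each of its vertices is joined to $S_0$ by a path in $H[W\cup S_0]$. Let $e(W;S_0)$ be the number of edges of $H[W\cup S_0]$ that meet $W$.

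**Proposition 5.1.** *Fix $|t|<t_*$ and $0<\eta\le1$. There is $c>0$ such that, for all $s\ge1$ and $U\subset V$ with $|U|\le s$, with probability at least $1-4e^{-cs}$,*
$$\langle y,M_{H[U]}(t)y\rangle+d\,t\langle y,Py\rangle\ge-\eta s\qquad\text{for all }y\in[-1,1]^U.$$

**Proposition 5.2.** *Fix $0<\eta\le1$.*

*(a) Under (3.2), there is $\zeta>0$ such that w.h.p. the following holds. If $H[S]$ is connected and $\omega_S\le\zeta$ on $S$, then $\langle y,M_{H[S]}(t)y\rangle\ge-5\eta|S|$ for all $y\in[-1,1]^S$ and $|t|<t_*$.*

*(b) For each $\zeta>0$ there is $\zeta'>0$ such that, for all $s\ge1$ and $U\subset V$ with $|U|\le2s/\zeta$, the following holds with probability at least $1-e^{-s}$. If $S_0\subset U$, $W$ is attached to $S_0$, $|W\cup S_0|\le s$, and $\omega_{W\cup S_0}\le\zeta'$ on $W$, then $e(W;S_0)\le|W|+\eta s$.*

*Proof of Theorem 3.1(i).* The matrix $X=M_H(t)+d\,tP$ has bounded absolute row sums. By Lemma 2.4, it suffices to show for each $0<\eta\le1$ that w.h.p.
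$$\langle y,Xy\rangle\ge-C\eta|\operatorname{supp}y|\qquad\text{for all }y\in[-1,1]^V,\tag{5.2}$$
with $C$ depending only on $d$.

Put $k=\lceil1/\eta\rceil$. Choose $\eta\ge\zeta_0>\zeta_1>\dots>\zeta_k$ so that Proposition 5.2(a) holds with $\zeta_0$, and Proposition 5.2(b) holds with each pair $(\zeta,\zeta')=(\zeta_i,\zeta_{i+1})$. Let $\kappa=\eta\zeta_k^2/4$. For $s>\zeta_kD$, consider the sets
$$U=\{v:f(v)\ge\zeta_i/2\},\qquad f\in\mathcal N_s(\kappa),\quad0\le i<k.$$
Each has $|U|\le2s/\zeta_i$, and there are $e^{o(s)}$ of them because $D\gg\log n$. To each, apply Proposition 5.2(b), and apply Proposition 5.1 with $(2s/\zeta_i,\eta\zeta_i/2)$ in place of $(s,\eta)$. By a union bound over $s,f,i$, w.h.p. all these conclusions hold, together with Proposition 5.2(a). We work on this event.

Let $y$ have support $S$ of size $s$. If $s\le\zeta_kD$, put $U=S_0=\emptyset$ and $W=S$; then $\omega_S\le\zeta_k$ everywhere. Otherwise, choose $i<k$ such that at most $\eta s$ vertices of $S$ have $\omega_S\in(\zeta_{i+1},\zeta_i]$. Choose $f\in\mathcal N_s(\kappa)$ with $\|f-\omega_S\|^2\le\kappa s$, let $U$ be the corresponding set, and put
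$$S_0=S\cap U,\qquad W=\{v\in S\setminus U:\omega_S(v)\le\zeta_{i+1}\}.$$
At most $4\kappa s/\zeta_i^2\le\eta s$ vertices outside $U$ have $\omega_S>\zeta_i$. So $S_0\cup W$ misses at most $2\eta s$ vertices of $S$. At a cost of $C\eta s$ in (5.2), we may set $y$ to zero on these vertices.

Let $y_U$ be the restriction of $y$ to $U$. Since $\omega_S\le\eta$ on $W$, we have $|\langle y,Py\rangle-\langle y_U,Py_U\rangle|\le2\eta s$. Since $b_t(x,0)\ge0$,
$$\langle y,M_H(t)y\rangle\ge\langle y_U,M_{H[U]}(t)y_U\rangle+\Big[\sum_{w\in W}y_w^2+\sum_{uv}b_t(y_u,y_v)\Big],$$
where the last sum runs over the edges of $H[W\cup S_0]$ meeting $W$. In view of Proposition 5.1, it remains to bound the bracket.

Let $W'$ consist of the vertices of $W$ joined to $S_0$ in $H[W\cup S_0]$. A spanning forest rooted at $S_0$ assigns a distinct incident edge to each vertex of $W'$. By (2.1), each such vertex and its edge together contribute a nonnegative amount. By Proposition 5.2(b), at most $\eta s$ further edges meet $W'$, and they contribute at least $-5\eta s$. The rest of $W$ is a union of components of $H[W\cup S_0]$, which contribute at least $-5\eta s$ by Proposition 5.2(a). This proves (5.2). ∎

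We turn to the law of $H$. Give each vertex $d$ *half-edges*, so that there are $N=dn$ in total. Two half-edges are *adjacent* if their vertices are adjacent in $G$, so each has $\Delta=dD$ neighbors. A *pairing* $\pi$ is a perfect matching of the half-edges, and it defines a $d$-regular multigraph $H(\pi)$. It is *admissible* if all its pairs are adjacent and $H(\pi)$ has no cycle shorter than $g$, counting loops and double edges as cycles. Each factor arises from $(d!)^n$ pairings, so we may take $H=H(\pi)$ with $\pi$ uniform among admissible pairings.

Put $\gamma=D^{-1/10}$ and $\xi=D^{-1/5}$. Let $\Xi$ be the $N\times N$ matrix with entries $\mathbf 1\{a,b\text{ adjacent}\}/\Delta-1/N$. By (3.1), $\|\Xi\|\le1-\gamma$. For $1/\log n\le\rho\le1$, call a set $R$ of half-edges *$\rho$-typical* if every half-edge has $(1\pm\xi)\rho\Delta$ neighbors in $R$ and $\|\Xi_{R\times R}\|\le\rho(1-\gamma/2)$.

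**Lemma 5.1.** *(a) Admissible pairings exist.*

*(b) Condition on $\pi$ containing a given set of pairs, and suppose that the set $R$ of the remaining half-edges is $\rho$-typical. Then any adjacent $a,b\in R$ are paired with probability at most $(1+o(1))/(\rho\Delta)$, uniformly.*

*(c) If $g=3$, the given set has bounded size, and none of its pairs joins the vertices of $a$ and $b$, then this probability is $(1+o(1))/\Delta$.*

In the setting of (b), comparing total masses shows that the law of $\pi(a)$ is within $o(1)$ in total variation of the uniform law on the neighbors of $a$ in $R$.

**Lemma 5.2.** *(a) $\mathbb P(F\subset H)\le(C/D)^{e(F)}$ for every subgraph $F$ of $G$.*

*(b) Fix $B>1$. Uniformly over $U\subset V$ and symmetric $w:U\times U\to[1/B,B]$,*
$$\mathbb E\prod_{uv\in E(H[U])}w_{uv}\le3\exp\Big(\frac d2\sum_{u,v\in U}P_{uv}(w_{uv}-1)+o(1)|U|\Big).$$

We first use these lemmas, and prove them at the end of the section.

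*Proof of Proposition 5.1.* Let $\mu$ be the standard Gaussian measure on $\mathbb R^U$, and let
$$K(x,x')=(1-t^2)^{-1/2}e^{-b_t(x,x')/2}.$$
This is the density of a pair of standard Gaussians with correlation $t$, relative to an independent pair. Consequently,
$$\mathbb EK(x,x')=e^{tmm'}\qquad\text{for independent }x\sim N(m,1),\ x'\sim N(m',1).\tag{5.3}$$
Let $K_B$ be $K$ truncated to $[1/B,B]$, and define
$$Z=\int\prod_{uv\in E(H[U])}K_B(x_u,x_v)\,\exp\Big(-\frac d2\sum_{u,v\in U}P_{uv}\big(K_B(x_u,x_v)-1\big)\Big)\,\mu(dx).$$
Lemma 5.2(b) and Fubini's theorem give $\mathbb EZ\le3e^{o(1)s}$. We will show that a violating vector $y$ makes $Z$ exponentially large. Put $\delta^2=\eta/(2d)$. The constants $B$, $\ell$ and $\kappa$ will be chosen in this order.

There are at most $sD^{j-1}$ cycles of length $j$ in $G[U]$. By Lemma 5.2(a), the probability that $H[U]$ has $m=\lceil\kappa s\rceil$ vertex-disjoint cycles of length at most $\ell$ is at most $(C_\ell s/D)^m/m!\le e^{-s}$. Outside this event, take a maximal family of such cycles and delete all edges at its vertices. This removes at most $d\ell\kappa s$ edges, and leaves a graph $F$ on $U$ of girth greater than $\ell$.

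Take $\Gamma$ from Lemma 2.3. For $y\in[-1,1]^U$, let $\nu=N(\delta y,\Gamma)$. We bound $\log Z$ from below by Lemma A.4, which requires three estimates.

First, the relative entropy is
$$\begin{aligned}\operatorname{KL}(\nu\|\mu)&=\tfrac12\big(\delta^2\|y\|^2+\operatorname{Tr}\Gamma-|U|-\log\det\Gamma\big)\\&=\tfrac12\delta^2\|y\|^2-\tfrac12e(F)\log(1-t^2)+O(\varepsilon_\ell s).\end{aligned}$$

Second, on each edge of $F$ we have $\mathbb E_\nu b_t(x_u,x_v)=\delta^2b_t(y_u,y_v)+O(\varepsilon_\ell)$. The means and covariances are bounded and $\log K$ is quadratic. So replacing $\log K$ by $\log K_B$ changes its expectation by at most some $\varepsilon_B'$, with $\varepsilon'_B\to0$ as $B\to\infty$. Allowing for the deleted edges,
$$\begin{aligned}\sum_{uv\in E(H[U])}\mathbb E_\nu\log K_B(x_u,x_v)\ge{}&-\tfrac12e(F)\log(1-t^2)-\tfrac12\delta^2\sum_{uv\in E(H[U])}b_t(y_u,y_v)\\&-C(\varepsilon_\ell+\varepsilon_B'+\ell\kappa\log B)s.\end{aligned}$$

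Third, $K_B$ is bounded and continuous. Its Gaussian expectation is therefore uniformly continuous in the mean and covariance, on bounded sets. Comparing with identity covariance and using (5.3), we get for $u\ne v$
$$\mathbb E_\nu K_B(x_u,x_v)\le1+t\delta^2y_uy_v+\delta^4+2/B+C_B(\varepsilon_\ell+\Gamma_{uv}^2).$$
Here $\sum_{u,v}P_{uv}\Gamma_{uv}^2\le\operatorname{Tr}\Gamma^2/D\le C_t^2s/D$.

When the three estimates are combined, the terms $e(F)\log(1-t^2)$ cancel. Take $B$ large, then $\ell$ large, then $\kappa$ small, and finally $n$ large. We obtain, for all $y\in[-1,1]^U$,
$$\log Z\ge-\frac{\delta^2}2\Big(\langle y,M_{H[U]}(t)y\rangle+d\,t\langle y,Py\rangle\Big)-\frac d2\delta^4s-\frac{\delta^2\eta}8s.$$
If some $y$ violates the proposition, then $\log Z\ge\delta^2\eta s/8$. Markov's inequality completes the proof. ∎

*Proof of Proposition 5.2.* Fix $S_0\subset V$, integers $m\ge0$ and $j\ge1$, and $\beta>0$. Consider the event that some set $W$ of size $m$ is attached to $S_0$, with $\sum_{w\in W}\omega_{W\cup S_0}(w)\le\beta$ and $e(W;S_0)\ge m+j$. We claim that its probability is at most
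$$C^{|S_0|+m}(C\beta/j)^j.\tag{5.4}$$
Indeed, on this event $H$ contains a forest with $m$ edges, rooted at $S_0$ and covering $W$, together with $j$ further edges inside $W\cup S_0$ that meet $W$. Recording the numbers of children in breadth-first order shows that $G$ has at most $4^{|S_0|+m}D^m$ such forests. Given the forest, there are at most $(e\beta D/j)^j$ choices for the further edges. Lemma 5.2(a) gives (5.4).

For (b), take $j=\lceil\eta s\rceil$ and $\beta=\zeta's$, and sum over $S_0\subset U$ and $m$. For small $\zeta'$, the total is at most $4^{s/\zeta}(s+1)C^s(C\zeta'/\eta)^{\eta s}\le e^{-s}$.

For (a), let $j$ be the cyclomatic number of $H[S]$, and let $s=|S|$. If $j<r_d$, then $M_{H[S]}(t)\succeq0$ by definition. If $j\le\eta s$, the claim follows by applying (2.1) to a spanning tree and to the $j$ other edges. It remains to exclude sets with $j\ge\max(r_d,\eta s)$.

Apply (5.4) with $S_0$ a single vertex, $m=s-1$ and $\beta=s\min(\zeta,s/D)$. Sum over this vertex and over $s\le j/\eta$. The probability that such a set exists, for a given $j$, is then at most
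$$n\big(C_\eta\min(\zeta,j/D)\big)^j.$$
With $\zeta=e^{-2}/C_\eta$, the values $j\ge\log n$ contribute $O(1/n)$. The values $r_d\le j<\log n$ contribute $O(n/D^{r_d})$, which settles the first alternative in (3.2).

Under the second alternative, these values of $j$ cannot occur. Indeed, $H[S]$ has average degree at least $2+\eta$, since $j-1\ge j/2\ge\eta s/2$. Lemma A.3 then gives $s\ge(1+\eta)^{\lfloor(g-1)/2\rfloor}>(\log n)/\eta$, so $j>\log n$. ∎

*Proof of Theorem 3.1(ii).* Let $Q=p_k(A)/(dq^{k-1})$ be the doubly stochastic matrix of the $k$-step non-backtracking walk. Fix $\eta,\kappa>0$. Let $s\ge\kappa D$ and $m=\lceil s\log^2n/D\rceil$, and let $f\in[-1,1]^V$ have $\|f\|_1\le s$. We claim that, for some $c=c(\eta)>0$,
$$\mathbb P\big(|\langle f,(Q-P^k)f\rangle|>\eta s\big)\le4e^{-cm}.\tag{5.5}$$

Perform $m$ trials, independently given $\pi$. A trial starts at $v$ with probability $|f(v)|/s$, and is void with the remaining probability. From $v$, it runs a $k$-step non-backtracking walk in $H$, ending at some $v'$. Its score is $\operatorname{sign}(f(v))f(v')$, and a void trial scores $0$. Call a history *light* if every vertex has at most $\xi D/2$ visited $G$-neighbors.

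First condition on $\pi$. The scores have mean $\langle f,Qf\rangle/s$, so w.h.p. their average is within $\eta/2$ of this value. Each position of a walk equals any given vertex with probability at most $1/s$. So a $G$-neighborhood receives $O(\log^2n)$ visits in expectation, and at most $k+1$ from each trial. By Lemma A.1 and a union bound, w.h.p. the whole history is light. Both statements are uniform in $\pi$.

Now expose $\pi$ only as the walks use it. After a light history, the unexposed half-edges form a $1$-typical set throughout the next trial. That trial starts at a visited vertex with probability at most $(k+1)m/s=o(1)$. By Lemma 5.1(b), each step along an unexposed half-edge is within $o(1)$ in total variation of a step of $P$, and so reaches an unvisited vertex with probability $1-o(1)$. The conditional mean score is therefore $\langle f,P^kf\rangle/s+o(1)$.

By Lemma A.2, the probability that the history stays light while the average score differs from $\langle f,P^kf\rangle/s$ by more than $\eta/2$ is at most $2e^{-cm}$. Given any $\pi$ in the event of (5.5), this happens with probability at least $1/2$. This proves (5.5).

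We have $|\mathcal N_s(\kappa)|=e^{o(m)}$ and $m\ge\kappa\log^2n$. So w.h.p. the event in (5.5) occurs for no $s\ge\kappa D$ and no $f\in\mathcal N_s(\kappa)$. Then every $y\in[-1,1]^V$ with support of size $s\ge\kappa D$ satisfies
$$|\langle Py,(Q-P^k)Py\rangle|\le(\eta+4\sqrt\kappa)s.$$
For $s<\kappa D$, the left side is at most $2\|Py\|^2\le2s^2/D\le2\kappa s$. Apply Lemma 2.4 to $\pm P(Q-P^k)P$. ∎

It remains to prove the two lemmas. The first uses switchings along long alternating cycles, counted by random walks. Granet and Joos (2023) used this technique for perfect matchings of dense robust expanders.

*Proof of Lemma 5.1.* Put $L=\lceil D^{1/10}\log^2n\rceil$, so that $L\ge g$. Let $\pi$ be any pairing, not necessarily admissible, and let $R$ be a $\rho$-typical union of its pairs. An *alternating walk* of length $j$ is a sequence $x_0,y_1,x_1,\dots,x_{j-1},y_j$ in $R$ with $x_{i-1}$ adjacent to $y_i$ and $x_i=\pi(y_i)$. Its *stations* are $\{x_0\}$, the pairs $\{y_i,x_i\}$ for $0<i<j$, and $\{y_j\}$. The walk is *clean* if any two stations, except possibly the pair of end stations, are at distance at least $g$ in $H(\pi)$.

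We claim that, for $j\in\{L-1,L\}$ and prescribed endpoints, the number of alternating walks and the number of clean ones are both
$$(1+o(1))(\rho\Delta)^j/|R|.\tag{5.6}$$

Let $T$ be the adjacency matrix of $R$ divided by $(1+\xi)\rho\Delta$. There is a diagonal matrix $\Lambda$ with entries in $[0,2\xi]$ such that $T_0=T+\Lambda$ is doubly stochastic. By typicality, $T_0$ has norm at most $1-\gamma/3$ on $\mathbf 1^\perp$. Call a product of copies of $T_0$ and permutation matrices *long* if it contains at least $L/4$ copies of $T_0$. All entries of a long product are $(1+o(1))/|R|$.

Now take a product with $j$ copies of $T_0$, and replace one copy by $\Lambda$. One side of this copy is long and the other is doubly stochastic, so the resulting entries are $O(\xi/|R|)$. Hence replacing every $T_0$ by $T$ lowers each entry by $O(L\xi/|R|)$. Since $L\xi\to0$, this proves (5.6) for all walks.

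Next, weight walks by $T$, and fix two stations that are not both ends. They cut the walk into three arcs, one of which is long. Generate the other two arcs from the endpoints inwards. When the later of the two stations is generated, only $O(d^g)$ choices place it within distance $g$ of the other, and each has weight at most $1/(\rho\Delta)$. The long arc then contributes at most $2/|R|$. The fraction of walks that are not clean is thus $O(L^2d^g/(\rho\Delta))$, which is $O(D^{-3/10}\log^5n)=o(1)$ by (3.1). The claim follows.

Suppose that $ab\in\pi$, and take a clean walk of length $L$ from $a$ to $b$. The *switching* along it replaces $ab$ and the pairs $y_ix_i$ by the adjacent pairs $x_{i-1}y_i$. It creates no cycle shorter than $g$. To see this, regard $\{a,b\}$ as a single station. On such a cycle, each run of old edges would begin and end at the same station. The new edges on the cycle would then form a closed trail in a cycle of $L$ stations, so there would be $L\ge g$ of them.

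For (a), choose a pairing that minimizes the number of nonadjacent pairs plus the number of cycles shorter than $g$. The set of all half-edges is $1$-typical. If the minimum were positive, switching out an offending pair would lower it.

For (b), each admissible extension containing $ab$ has $(1+o(1))(\rho\Delta)^L/|R|$ switchings, all leading to admissible extensions. A switching leading to a given $\pi'$ is determined by an alternating walk for $\pi'$ of length $L-1$, from $\pi'(a)$ to $\pi'(b)$. Double counting with (5.6) proves (b).

For (c), the set $R$ is $1$-typical. By (b), in all but an $o(1)$ fraction of the extensions $\pi'$, the vertices of $a$ and $b$ are not joined in $H(\pi')$. For such a $\pi'$, take any clean walk of length $L-1$ from $\pi'(a)$ to $\pi'(b)$, and perform the reverse switching. Its inner stations are at distance at least $2$ from $a$ and $b$, so cleanliness rules out double edges. The result is an admissible pairing containing $ab$. Each such pairing arises at most once for each of its alternating walks of length $L$ from $a$ to $b$. Double counting gives the matching lower bound. ∎

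The second lemma uses exposure in random order, as in the proof of Brégman's theorem by Radhakrishnan (1997).

*Proof of Lemma 5.2.* Independently of $\pi$, give the half-edges i.i.d. labels $\rho_a\in[0,1]$ with $\mathbb P(\rho_a\le x)=\sqrt x$. Visit them in decreasing order of label, and expose $\pi(a)$ whenever $a$ is still unexposed. Given $\pi$, the pair labels $\rho_e=\max_{a\in e}\rho_a$ are i.i.d. uniform. When $a$ is visited, the unexposed set is $R(\rho_a)$, where $R(\rho)$ is the union of the pairs with $\rho_e\le\rho$.

Let $\mathcal T$ be the event that $R(\rho)$ is $\rho$-typical for all $\rho\in[1/\log n,1]$. We first show that $\mathbb P(\mathcal T\mid\pi)=1-o(1)$, uniformly in $\pi$. For a fixed $\rho$, Lemma A.1 shows that a given half-edge has $(1\pm\xi/4)\rho\Delta$ neighbors in $R=R(\rho)$, except with probability $2e^{-c\xi^2\rho\Delta}$. With $|\Xi|=(\Xi^2)^{1/2}$, we also have
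$$\|\Xi_{R\times R}\|\le\big\||\Xi|_{R\times R}\big\|=\Big\|\sum_{a\in R}|\Xi|^{1/2}\mathbf 1_a\mathbf 1_a^{\mathsf T}|\Xi|^{1/2}\Big\|.$$
Grouped by pairs, the summands are independent, and have norm at most $2\max_a|\Xi|_{aa}\le2\Delta^{-1/2}$. The mean of the sum is $\rho|\Xi|$. By Lemma A.1, the norm is at most $(1+\gamma/4)(1-\gamma)\rho$, except with probability $Ne^{-c\gamma^2\rho\sqrt\Delta}$. Both failure probabilities are smaller than every power of $1/n$. Take a union bound over a geometric grid of values of $\rho$ with ratio at most $1+\xi/4$. Monotonicity in $\rho$ covers the values in between.

Call the step at $a$ *regular* if $a$ is unexposed, $\rho_a\ge1/\log n$, and $R(\rho_a)$ is $\rho_a$-typical. This is determined by the labels and the earlier exposures, and Lemma 5.1(b) applies at each regular step. On $\mathcal T$, the regular steps are exactly those exposing the pairs with $\rho_e\ge1/\log n$.

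(a) Let $\sigma$ be a set of $m$ disjoint adjacent pairs. Let $Y$ be the product, over the regular steps at half-edges $a$ covered by $\sigma$, of $\frac12\rho_a\Delta\,\mathbf 1\{\pi(a)=\sigma(a)\}$. Each factor has conditional mean at most $1$, so $\mathbb EY\le1$. On $\mathcal T\cap\{\sigma\subset\pi\}$,
$$\log(\Delta^m/Y)=\sum_{e\in\sigma}\Big[\mathbf 1\{\rho_e\ge1/\log n\}\log(2/\rho_e)+\mathbf 1\{\rho_e<1/\log n\}\log\Delta\Big].$$
Given $\pi$, the right side is nonnegative with mean at most $4m$. So for every $\pi\supset\sigma$ we have $Y\ge(e^{-8}\Delta)^m$ with conditional probability at least $1/3$. Hence $\mathbb P(\sigma\subset\pi)\le3(e^8/\Delta)^m$. A graph with $m$ edges corresponds to at most $d^{2m}$ sets $\sigma$, which proves (a).

(b) Extend $w$ by $1$ outside $U\times U$, regard it as a weight on pairs, and put $\bar w(u)=\sum_vP_{uv}w_{uv}$. At a regular step $a$, let $w_a^*$ be the conditional mean of the weight of the pair being exposed. Let $Y$ be the product of $w_{a\pi(a)}/w_a^*$ over the regular steps. Then $\mathbb EY=1$, and steps at vertices outside $U$ contribute the factor $1$.

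For $e\in\pi$, let $a(e)$ be its half-edge with the larger label, and let $u(e)$ be the vertex of $a(e)$. We compare $\log Y$ with
$$Y'=\sum_{e\in\pi}\big(\log w_e-\log\bar w(u(e))\big).$$
Only the at most $d|U|$ pairs meeting $U$ contribute to either quantity. Such a pair has $\rho_e<1/\log n$ with probability $o(1)$, and it then contributes at most $2\log B$ to the difference.

Otherwise, on $\mathcal T$, Lemma 5.1(b) gives, with $a=a(e)$,
$$w_a^*=\frac1{\rho_e\Delta}\sum_{b\in R(\rho_e),\ b\text{ adjacent to }a}w_{ab}+o(1).$$
Given $\pi$, $a(e)$ and $\rho_e$, each other pair lies in $R(\rho_e)$ independently with probability $\rho_e$. So the normalized sum has mean $\bar w(u(e))+o(1)$ and variance $O(B^2\log n/\Delta)$. It follows that $\mathbb E[|\log Y-Y'|\mathbf 1_{\mathcal T}\mid\pi]=o(1)|U|$, uniformly in $\pi$.

Given $\pi$, the $u(e)$ are independent and uniform on the two ends of $e$. Thus $\sum_e\log\bar w(u(e))$ is symmetrically distributed about $\frac d2\sum_u\log\bar w(u)$. Together with Markov's inequality, this shows that, with conditional probability at least $1/3$,
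$$\log Y\ge\sum_{e\in\pi}\log w_e-\frac d2\sum_u\log\bar w(u)-o(1)|U|.$$
Now use $\mathbb EY=1$ and $\log\bar w(u)\le\bar w(u)-1$. ∎

## 6 Applications

We illustrate Corollary 4.1 on two families of hosts. In both, $H$ is a uniformly random $d$-factor.

### 6.1 Dense Hosts

Suppose that $D/n\to\alpha>1/2$. The matrix $\mathbf 1\mathbf 1^{\mathsf T}-A_G$ is nonnegative with row sums $n-D$, so $\lambda(G)\le n-D$. Hence $H$ is w.h.p. almost Ramanujan in *every* regular host with
$$\alpha\ge\frac{\sqrt{d-1}}{1+\sqrt{d-1}}.$$
For cubic factors, this density is $2-\sqrt2$. It cannot be lowered, because a regular host with an independent set of size $n-D$ has the eigenvalue $-(n-D)$.

### 6.2 Random Regular Band Graphs

Place the vertices on $\mathbb Z/n\mathbb Z$, and let $H$ be uniform among the $d$-regular graphs whose edges have length at most $w$, where $w/n\to\beta\in(0,1/2)$. The nontrivial eigenvalues of $P$ are
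$$\frac1{2w}\Big(\frac{\sin((2w+1)\pi k/n)}{\sin(\pi k/n)}-1\Big),\qquad0<|k|\le n/2.$$
These are $O(1/|k|)$, and they converge to $\sin(2\pi\beta k)/(2\pi\beta k)$ for each fixed $k$. Since $|\sin kx|\le|k||\sin x|$, the largest limit in modulus occurs at $k=\pm1$. Therefore
$$\lambda(H)\to\varphi\Big(\frac{\sin2\pi\beta}{2\pi\beta}\Big)\quad\text{in probability}.$$
The band constraint has no effect on the limiting spectral gap precisely when $\sin(2\pi\beta)\le2\pi\beta/\sqrt{d-1}$.

## A Inequalities

**Lemma A.1** (Chernoff bounds; Tropp, 2012). *Let $Y_i$ be independent positive semidefinite $N\times N$ matrices with $\|Y_i\|\le b$ and $\|\sum_i\mathbb EY_i\|\le\mu$. For $0<u\le1$,*
$$\mathbb P\Big(\Big\|\sum_iY_i\Big\|\ge(1+u)\mu\Big)\le Ne^{-u^2\mu/(3b)}.$$
*If $N=1$ and $\sum_i\mathbb EY_i=\mu$, the same bound holds for $\mathbb P(\sum_iY_i\le(1-u)\mu)$.*

**Lemma A.2** (Azuma's inequality). *Martingale differences $Y_1,\dots,Y_m$ with $|Y_i|\le b$ satisfy $\mathbb P(|\sum_iY_i|\ge x)\le2e^{-x^2/(2mb^2)}$.*

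**Lemma A.3** (Moore bound; Alon et al., 2002). *A graph with average degree $\bar d\ge2$ and girth at least $g$ has at least $(\bar d-1)^{\lfloor(g-1)/2\rfloor}$ vertices.*

**Lemma A.4** (Gibbs variational inequality). *For probability measures $\mu,\nu$ and bounded measurable $\Phi$,*
$$\log\int e^\Phi\,d\mu\ge\int\Phi\,d\nu-\operatorname{KL}(\nu\|\mu).$$
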